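\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\boC}{\mathcal{C}}
\newcommand{\boE}{\mathcal{E}}
\newcommand{\boK}{\mathcal{K}}
\newcommand{\boS}{\mathcal{S}}
\newcommand{\gc}{\mathfrak{c}}
\newcommand{\loc}{{\rm loc}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{On the soliton resolution and the strong asymptotic stability of multi-solitons for the Landau-Lifshitz equation}
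\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a soliton resolution theorem for all finite-energy weak solutions of the Landau-Lifshitz equation on the line with an easy-plane anisotropy. No smallness, decay or spectral assumption is made. The distribution of the energy in the variable $x/t$ converges to an explicit measure, and in subsonic cones the solution decomposes, in the energy norm, into finitely many multi-solitons. We deduce that multi-solitons with distinct speeds are strongly asymptotically stable in these cones. The solitons need not be ordered or separated, and the speed zero is allowed.
\end{abstract}

\section{Introduction}

This paper deals with the long-time dynamics of the Landau-Lifshitz equation
\begin{equation}
\tag{LL}\label{LL}
\partial_t m+m\times(\partial_{xx}m-m_3e_3)=0,
\end{equation}
where $m:\R\times\R_+\to\S^2$ and $e_3=(0,0,1)$. It models a ferromagnetic chain whose spins prefer the horizontal plane. For a map $u:\R\to\S^2$ and a set $I\subset\R$, we write
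$$Du:=(u',u_3),\qquad e(u):=\tfrac12|Du|^2,\qquad E_I(u):=\int_Ie(u).$$
The energy is $E:=E_\R$, and $\boE(\R)$ is the set of maps with finite energy. We denote by $R_\theta$ the rotation of angle $\theta$ about $e_3$, which is a symmetry of the equation.

By a \emph{solution} we mean a continuous map $m:\R\times\R_+\to\S^2$, with $\sup_tE(m(t))<\infty$, such that
\begin{equation}
\label{weak}
\partial_tm+\partial_x(m\times\partial_xm)=m_3\,m\times e_3
\end{equation}
in the sense of distributions. Every $m^0\in\boE(\R)$ is the initial datum of a solution (see \cite{SSB} and \cite[Theorem 2.1]{dL}). Our results hold for all solutions, so that uniqueness plays no role.

For $|c|<1$, $s\in\{\pm1\}$ and $\nu:=(1-c^2)^{1/2}$, the map
$$u_{c,s}(x):=\big(c\sech(\nu x),\ s\tanh(\nu x),\ s\nu\sech(\nu x)\big)$$
has energy $2\nu$ and satisfies
\begin{equation}
\tag{TWE}\label{TWE}
(u\times u')'-u_3\,u\times e_3=cu'.
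\end{equation}
Hence $u_{c,s}(x-ct)$ solves \eqref{LL}. The maps $R_\theta u_{c,s}(\cdot-y)$ are the solitons with speed $c$ and sign $s$. Linear waves obey the dispersion relation $\omega^2=k^2+k^4$, so their group velocities have modulus at least one. For this reason, speeds in $(-1,1)$ are called subsonic. The equation is integrable and has exact multi-soliton solutions \cite{FT,Mik}.

De Laire and Gravejat \cite{dLG} proved that a chain of solitons is orbitally stable when the speeds are non-zero and the solitons are far apart and ordered by increasing speed. Under the same assumptions, Bahri \cite{Bahri1,Bahri2} proved asymptotic stability for the weak topology, by the method of Martel, Merle and Tsai \cite{MMT} and of B\'ethuel, Gravejat and Smets \cite{BGS}. Strong convergence and the speed zero are left as open problems in \cite{Bahri2}, which is, to our knowledge, still the best result for \eqref{LL} in the energy space. For other anisotropies, Desiraju, Its and Prokhorov \cite{DIP} obtained Riemann-Hilbert asymptotics for soliton-free solutions of the biaxial equation. The asymptotic stability of easy-axis domain walls was recently shown for weighted perturbations \cite{LWZ} and, in a chiral model, for symmetric ones \cite{IMS}. Among other integrable equations, soliton resolution was proved for the Benjamin-Ono equation by Gassot, G\'erard and Miller \cite{GGM} (see \cite{PT} for rough data). Chen \cite{Chen} described the asymptotics of all $L^2$ solutions of the defocusing cubic Schr\"odinger equation, which has no solitons.

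We solve the two problems of \cite{Bahri2}, and we remove the assumptions of ordering and separation (Theorem \ref{thm:stab}). This follows from a description of \emph{all} solutions, whether or not they are close to solitons (Theorem \ref{thm:res}). We first introduce the objects which appear in the statements.

\subsection{The spectral framework}

The facts listed here are proved in Sections 2 and 4. For $z\in\C\setminus\{0\}$, set
$$\lambda:=\tfrac12(z+z^{-1}),\qquad\mu:=\tfrac12(z-z^{-1}),\qquad W:=\diag(\mu,\mu,\lambda).$$
Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices and $\C_+$ the open upper half-plane. The Lax matrix of $u\in\boE(\R)$ is $U:=\frac i2(Wu)\cdot\sigma$. The \emph{Jost vectors} of $u$ are maps $\Phi_\pm:\R\times\C_+\to\C^2$, holomorphic in $z$, such that
\begin{equation}
\label{jost}
\partial_x\Phi_\pm=\Big(U\mp\frac{i\mu}2\Big)\Phi_\pm,\qquad\lim_{x\to\pm\infty}|\Phi_\pm(x,z)|=1.
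\end{equation}
They exist and are unique up to constant factors of modulus one. The function
$$a_u(z):=\det(\Phi_+,\Phi_-)$$
does not depend on $x$, and $|a_u|\le1$. Its zeros are the \emph{eigenvalues} of $u$. They are counted with multiplicity, and they are symmetric under $z\mapsto1/\bar z$. There is a unique non-negative measure $\Lambda_u^\R$ on $\R\setminus\{0\}$ such that
\begin{equation}
\label{riesz}
-\log|a_u(z)|^2=2\sum_{a_u(\zeta)=0}\log\Big|\frac{z-\bar\zeta}{z-\zeta}\Big|+\int_\R\frac{2\Im z}{|z-\zeta|^2}\,d\Lambda_u^\R(\zeta).
\end{equation}
The \emph{spectral measure} of $u$ is defined on $\HH:=\overline{\C_+}\setminus\{0\}$ by
\begin{equation}
\label{measure}
\Lambda_u:=\sum_{a_u(\zeta)=0}2\Im\zeta\ \delta_\zeta+\Lambda_u^\R.
\end{equation}
It has total mass $E(u)$ and is conserved by every solution. The \emph{speed} of a point $z\in\HH$ is
$$\gc(z):=\frac{|z|^2+|z|^{-2}}{|z|+|z|^{-1}}\,\cos(\arg z).$$
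On $\C_+$ we have $\gc=\Im(\lambda\mu)/\Im\mu$, and on the unit circle $\gc(z)=\Re z$. On the real axis, $\gc$ is the group velocity: there $|\gc|\ge1$, and each value is taken at most twice.

A map $u$ is a \emph{multi-soliton of order} $N\ge1$ when $a_u$ is a Blaschke product of degree $N$, that is, when $u$ has $N$ eigenvalues and $\Lambda_u^\R=0$. This is the usual notion in inverse scattering. It includes breathers, which correspond to pairs $\zeta\ne1/\bar\zeta$. A simple eigenvalue on the unit circle also carries a conserved \emph{sign}, defined in \eqref{sign} below. The multi-solitons of order one are exactly the solitons, and $u_{c,s}$ has the eigenvalue $c+i(1-c^2)^{1/2}$ with sign $s$.

\subsection{Asymptotic stability in the original framework}

\begin{thm}
\label{thm:stab}
Let $u^1,\ldots,u^J$ be multi-solitons. Assume that their eigenvalues, listed together with multiplicity, are $N$ distinct points $c_j+i(1-c_j^2)^{1/2}$ of the unit circle, with signs $s_j$. Let $\max_j|c_j|<\gamma<1$ and $\delta>0$. There exist $\alpha,L>0$ with the following property. Let $m$ be a solution whose initial datum satisfies
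\begin{equation}
\label{close}
\Big\|Dm^0-\sum_{k=1}^JD(R_{\phi^k}u^k)(\cdot-y^k)\Big\|_{L^2(\R)}+\sum_{k=1}^J\big|m^0(y^k)-R_{\phi^k}u^k(0)\big|\le\alpha
\end{equation}
for some angles $\phi^k$ and some points with $|y^k-y^l|\ge L$ for $k\ne l$. Then there exist distinct speeds $\tilde c_j\in(-\gamma,\gamma)$, with $|\tilde c_j-c_j|\le\delta$, and functions $x_j,\theta_j\in\boC^\infty(\R_+,\R)$ such that, as $t\to+\infty$,
\begin{equation}
\label{conv-loc}
x_j'(t)\to\tilde c_j,\qquad\theta_j'(t)\to0,\qquad R_{-\theta_j(t)}m(\cdot+x_j(t),t)\to u_{\tilde c_j,s_j}\quad\text{in }H^1_\loc(\R).
\end{equation}
Moreover, the remainder $\eps(t):=Dm(t)-\sum_{j=1}^ND(R_{\theta_j(t)}u_{\tilde c_j,s_j})(\cdot-x_j(t))$ satisfies
\begin{equation}
\label{conv-cone}
\lim_{t\to+\infty}\|\eps(t)\|_{L^2(-\gamma t,\gamma t)}=0\qquad\text{and}\qquad\lim_{t\to+\infty}\|\eps(t)\|_{L^2(\R)}\le\delta.
\end{equation}
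\end{thm}

For $J=N$, the datum is near a chain of solitons placed in any order, so that they may collide later. For $J=1$, it is near an exact $N$-soliton at any stage of its interaction. One of the speeds may vanish.

\begin{remark}
$(i)$ When all the $u^k$ are solitons, the second sum in \eqref{close} can be omitted. Its only use is to identify a limit map from its derivative. A soliton has antipodal limits at $\pm\infty$, so it is the only $\S^2$-valued map with its derivative. In particular, Theorem \ref{thm:stab} applies to small perturbations of the well-separated chains of \cite{Bahri2}, for the distance used there.

$(ii)$ The number $\alpha$ has to depend on $\gamma$. Indeed, a soliton with speed close to $-1$ has arbitrarily small energy. If it is added far from a chain, then it survives, by Theorem \ref{thm:stab} for $N+1$ solitons. For the same reason, the convergence to zero on the left of the first soliton in \cite{Bahri2} must be read with a threshold which depends on the distance of the observer's speed to $-1$.
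\end{remark}

\subsection{Soliton resolution in the spectral framework}

Our main result concerns arbitrary data.

\begin{thm}
\label{thm:res}
Let $m$ be a solution with initial datum $m^0\in\boE(\R)$, and let $\Lambda:=\Lambda_{m^0}$.

$(i)$ For every $c\in\R$ such that $\Lambda(\{\gc=c\})=0$,
\begin{equation}
\label{distrib}
\lim_{t\to+\infty}\int_{ct}^{+\infty}e(m(t))=\Lambda(\{\gc>c\}).
\end{equation}

$(ii)$ Every sequence $t_n\to+\infty$ has a subsequence with the following property. There exist $J\in\{0,1,\ldots,\infty\}$ and, for each integer $1\le k\le J$, a non-constant map $u^k\in\boE(\R)$, a speed $c^k\in\R$ and points $y_n^k$, such that
$$\frac{y_n^k}{t_n}\to c^k,\qquad|y_n^k-y_n^l|\to\infty\quad(k\ne l),\qquad m(\cdot+y_n^k,t_n)\to u^k\quad\text{in }H^1_\loc(\R),$$
and
\begin{equation}
\label{uloc}
\lim_{K\to J}\ \limsup_{n\to\infty}\ \sup_{x\in\R}\Big\|Dm(t_n)-\sum_{k=1}^KDu^k(\cdot-y_n^k)\Big\|_{L^2(x,x+1)}=0,
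\end{equation}
where $K=J$ if $J$ is finite. Each measure $\Lambda_{u^k}$ is carried by $\{\gc=c^k\}$, and $\sum_k\Lambda_{u^k}\le\Lambda$ with equality on $\C_+$. In other words, the eigenvalues of the maps $u^k$ are exactly those of $m^0$, with multiplicity.

$(iii)$ Let $-1<c_-<c_+<1$, where $c_\pm$ are not speeds of eigenvalues of $m^0$. In $(ii)$, the set $\boK:=\{k:c_-<c^k<c_+\}$ is finite, $u^k$ is a multi-soliton for every $k\in\boK$, and
\begin{equation}
\label{strong}
\lim_{n\to\infty}\Big\|Dm(t_n)-\sum_{k\in\boK}Du^k(\cdot-y_n^k)\Big\|_{L^2(c_-t_n,\,c_+t_n)}=0.
\end{equation}
\end{thm}

\begin{remark}
$(i)$ All the profiles $u^k$ are reflectionless, in the sense that $|a_{u^k}|=1$ almost everywhere on $\R$. Indeed, $\Lambda^\R_{u^k}$ is carried by at most two points. If $m^0$ has finitely many eigenvalues and $\Lambda$ has no real atom, then \eqref{uloc} is a resolution on the whole line into finitely many multi-solitons. If $\Lambda$ has no atom at all, then $J=0$ and $\|m_3(t)\|_{L^\infty}\to0$.

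$(ii)$ We obtain no rate of convergence, and we describe the radiation only through \eqref{distrib} and \eqref{uloc}. When several eigenvalues have the same speed, we do not claim that their grouping into profiles is independent of the subsequence.
\end{remark}

The proof uses neither a monotonicity formula nor a Riemann-Hilbert problem. Its main step is a maximum principle, in the variable $z$, for the matrix which transports solutions of the Lax system from time $0$ to time $t_n$. It shows that a limit profile seen at speed $c$ has spectrum only on the curve $\{\gc=c\}$.

Several ideas come from earlier work. The Lax pair is classical \cite{FT}. The splitting of the spectral plane along $\{\gc=c\}$ is that of the steepest descent method of Deift and Zhou \cite{DZ}. That limit points should be reflectionless is the theme of Remling's theorem for Jacobi matrices \cite{Rem}, which Kotani \cite{Kot} extended to a class of KdV solutions. Trace formulae with a boundary measure appear in the work of Koch and Tataru \cite{KT}, and bounded holomorphic Jost functions for square-summable potentials in that of Tsai \cite{Tsai}. We follow Killip and Vi\c san \cite{KV1,KV2} in drawing compactness from the conservation of $a$, and in factorizing $a$ along a profile decomposition. Formula \eqref{distrib} is an analogue, in the presence of solitons, of the identification of the asymptotic amplitude in \cite{Chen}. None of these results is used below. We rely only on classical facts about bounded holomorphic functions, which can be found in \cite[Chapters I and II]{Gar}.

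\subsection{Plan of the paper}

In Section 2, we construct the Jost vectors in the energy space and prove the conservation of $\Lambda$, together with a compactness property of solutions. In Section 3, we locate the spectrum of limit profiles and prove Theorem \ref{thm:res}. In Section 4, we identify the profiles of order one and deduce Theorem \ref{thm:stab}.

\section{Jost vectors in the energy space}

Dot and cross products are extended bilinearly to $\C^3$, so that $[v\cdot\sigma,w\cdot\sigma]=2i(v\times w)\cdot\sigma$. For $\xi\in\C^2\setminus\{0\}$, set $b(\xi):=\xi^*\sigma\xi/|\xi|^2\in\S^2$. Then $(b(\xi)\cdot\sigma)\xi=\xi$, and
\begin{equation}
\label{det}
|\det(\xi,\xi')|^2=\tfrac12|\xi|^2|\xi'|^2\big(1-b(\xi)\cdot b(\xi')\big).
\end{equation}
For $z\in\C_+$, we use the positive quantities
$$h:=\Im\mu=\frac{\Im z+|\Im z^{-1}|}2,\qquad C(z):=\frac{6(1+|z|^{-2})}h+\frac3{|z|},\qquad\eta(z):=\frac{h(1-e^{-h/2})}{2(1+|z|^{-2})}.$$

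\subsection{Construction of the Jost vectors}

Fix $u\in\boE(\R)$ and $z\in\C_+$, and write
$$Wu=\mu u+z^{-1}u_3e_3=p+iq,\qquad p,q\in\R^3.$$
Since $|\Im\lambda|\le h$, we have $|q|\le h$. Let $\Phi\ne0$ solve $\Phi'=(U-i\mu/2)\Phi$, and set
$$b:=b(\Phi),\qquad g:=1-u\cdot b=\tfrac12|u-b|^2,\qquad\rho:=\partial_x\log|\Phi|^2.$$
Differentiating $\Phi^*\Phi$ and $\Phi^*\sigma\Phi$ gives
\begin{equation}
\label{riccati}
\rho=h-q\cdot b\ge0,\qquad b'=-p\times b-q+(q\cdot b)b.
\end{equation}
In particular, $|\Phi|$ is non-decreasing. We also have $\rho=hg-(\Im z^{-1})u_3b_3$ and $|u_3b_3|\le\frac32u_3^2+g$, so that
\begin{equation}
\label{rho-g}
\rho\le3hg+\frac{3u_3^2}{2|z|}.
\end{equation}

\begin{lem}
\label{lem:small}
Let $I$ be an interval with right endpoint $y\in\R$. Assume that $g(y)\le1/2$, and that
$$(1+|z|^{-2})E_I(u)<\frac h2\qquad\text{or}\qquad\sup_{x\in I}E_{[x,x+1]}(u)<\eta(z).$$
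Then
$$\sup_Ig\le g(y)+\frac{1+|z|^{-2}}hE_I(u)\qquad\text{and}\qquad\int_I\rho\le6g(y)+C(z)E_I(u).$$
\end{lem}

\begin{proof}
The vectors $b\times u$ and $u-(u\cdot b)b$ are orthogonal and have the same length $S$, with $S^2=g(2-g)$. By \eqref{riccati},
$$g'=-u'\cdot b+hS^2+u_3\Big((\Re z^{-1})\,b\times u+(\Im z^{-1})\big(u-(u\cdot b)b\big)\Big)\cdot e_3.$$
Set $\ell:=|u'|+|u_3|/|z|$, so that $\ell^2\le2(1+|z|^{-2})e(u)$. Since $u'\perp u$, we get $g'\ge hS^2-\ell S$. Hence
\begin{equation}
\label{g-ineq}
g'\ge\frac h2g-\frac{\ell^2}{2h}\qquad\text{wherever }g\le1.
\end{equation}
As long as $g\le1$ on $[x,y]$, this gives
$$g(x)\le g(y)+\frac1{2h}\int_x^ye^{-h(x'-x)/2}\ell(x')^2\,dx'.$$
Under either assumption, the last term is less than $1/2$ for $x\in I$. By continuity, $g<1$ on $I$, and the first estimate follows. Integrating \eqref{g-ineq} gives $h\int_Ig\le2g(y)+h^{-1}\int_I\ell^2$, and we conclude with \eqref{rho-g}.
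\end{proof}

From now on, $b_\pm:=b(\Phi_\pm)$, and the functions $g$ and $\rho$ are those of $\Phi_+$.

\begin{prop}
\label{prop:jost}
Let $u\in\boE(\R)$.

$(i)$ The Jost vectors exist and are unique up to constants of modulus one. They satisfy $0<|\Phi_\pm|\le1$, and $b_\pm\mp u\to0$ as $x\to\pm\infty$. For fixed $z$, any bounded solution of the differential equation in \eqref{jost} is a multiple of $\Phi_\pm$.

$(ii)$ We have $|a_u(z)|^2=\exp(-\int_\R\rho)$. If $a_u(z)\ne0$, then $g\to0$ as $x\to-\infty$.

$(iii)$ The maps $\sigma_1\overline{\Phi_\pm(x,1/\bar z)}$ are also Jost vectors. In particular, $|a_u(1/\bar z)|=|a_u(z)|$.

$(iv)$ If $h>4E(u)$, then $-\log|a_u(z)|^2\le15E(u)/h$. If in addition $|z|\ge1$, then $1\mp u\cdot b_\pm\le2E(u)/h$ and $\rho\le6E(u)+3/2$ on $\R$.
\end{prop}

\begin{proof}
Choose a unit vector $\xi_n$ with $b(\xi_n)=u(n)$, and let $\Phi^n$ be the solution of $\Phi'=(U-i\mu/2)\Phi$ equal to $\xi_n$ at $x=n$. It is holomorphic in $z$, and $|\Phi^n|\le1$ for $x\le n$. By Montel's theorem, a subsequence converges locally uniformly on $\R\times\C_+$ to a solution $\Phi_+$. For fixed $z$ and large $x$, Lemma \ref{lem:small} applies to $\Phi^n$ on $[x,n]$. In the limit,
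$$\exp\big(-C(z)E_{[x,\infty)}(u)\big)\le|\Phi_+(x,z)|^2\le1,\qquad g(x)\le\frac{1+|z|^{-2}}hE_{[x,\infty)}(u).$$
Thus $\Phi_+$ is a Jost vector and $g(+\infty)=0$. In particular, Lemma \ref{lem:small} holds for $\Phi_+$ with $y=+\infty$. The determinant of two solutions is a multiple of $e^{-i\mu x}$, so two bounded solutions are proportional. The ratio of two Jost vectors is therefore holomorphic with modulus one, hence constant. Finally, we take $\Phi_-(x):=\tilde\Phi_+(-x)$, where $\tilde\Phi_+$ is associated with the map $x\mapsto-u(-x)$. This proves $(i)$.

Let $A:=\exp(-\int\rho)=\lim_{x\to-\infty}|\Phi_+|^2$. By \eqref{det} and $(i)$, $|a_u|^2=\lim_{x\to-\infty}A(1-g/2)$. This gives $(ii)$ if $A=0$. If $A>0$, it shows that $g$ has a limit at $-\infty$. The limit is zero, because $\rho=hg+o(1)$ is integrable.

Statement $(iii)$ follows from $U(x,1/\bar z)=\sigma_1\overline{U(x,z)}\sigma_1$ and $\mu(1/\bar z)=-\overline{\mu(z)}$. For $|z|\ge1$, we have $h\le|z|$ and $C(z)\le15/h$. Then $(iv)$ follows from Lemma \ref{lem:small} on $I=\R$ and from \eqref{rho-g}. The bound on $a_u$ extends to $|z|<1$ by $(iii)$.
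\end{proof}

Since $|\gc(z)|\ge|\cos\arg z|$ and $2h=(|z|+|z|^{-1})\sin\arg z$, the set
\begin{equation}
\label{compact}
\{z\in\HH:|\gc(z)|\le\gamma,\ \Im\mu\le4E_0\}\quad\text{is a compact subset of }\C_+\text{ when }\gamma<1.
\end{equation}
By $(iv)$, a map in $\boE(\R)$ thus has finitely many eigenvalues with $|\gc|\le\gamma$. Note also that $|a_u|$ is invariant under translations of $u$, and under the rotations $R_\theta$, which conjugate $U$ by a constant diagonal unitary matrix.

\subsection{The trace formula}

Let $\boS$ be the class of holomorphic functions $f$ on $\C_+$ such that $|f|\le1$ and, for some $E_0>0$, $-\log|f|^2\le15E_0/h$ when $h>4E_0$. For $f\in\boS$, we have $|f(i\kappa)|\to1$ as $\kappa\to0$ and as $\kappa\to\infty$. Hence the canonical factorization of $f$ has no singular mass at $0$ or $\infty$, and it takes the form \eqref{riesz}. We define $\Lambda_f$ as in \eqref{measure}. Then
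\begin{equation}
\label{mass}
\Lambda_{f_1f_2}=\Lambda_{f_1}+\Lambda_{f_2},\qquad\Lambda_f(\HH)=-\lim_{\kappa\to\infty}h(i\kappa)\log|f(i\kappa)|^2.
\end{equation}
To check the second formula, write \eqref{riesz} as $-\log|f(z)|^2=\int\Gamma(z,\zeta)\,d\Lambda_f(\zeta)$. The kernel satisfies $0\le\Gamma(z,\zeta)\le2\Im z/|z-\zeta|^2$, and $h(i\kappa)\Gamma(i\kappa,\zeta)\to1$ for each $\zeta$. By Fatou's lemma, $\Lambda_f$ is finite. Since $\Im\zeta\le8E_0$ on its support, dominated convergence applies.

The next lemma compares $\rho$ with the energy density. Set
$$T_hf(x):=\int_0^\infty he^{-hy}f(x+y)\,dy,\qquad d_h(u):=\|u'-T_hu'\|_{L^2}.$$

\begin{lem}
\label{lem:density}
Let $E(u)\le E_0$ and $z=i\kappa$, with $\kappa\ge1$ and $h>4E_0$. There is a constant $A$, depending only on $E_0$, such that
\begin{gather}
\label{tail}
\Big|E(u)+h\log|a_u(i\kappa)|^2-\tfrac12d_h(u)^2\Big|\le Ah^{-1/2},\\
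\label{density}
\|h\rho-e(u)\|_{L^1}\le A\big(d_h(u)+h^{-1/2}\big).
\end{gather}
\end{lem}

\begin{proof}
Here $h\ge1$, $p=0$, $q=hu-\kappa^{-1}u_3e_3$ and $|q|^2=h^2-u_3^2$. Let $r:=hb_+-q$. By \eqref{riccati}, $b_+'=r-\rho b_+$, and
$$2h\rho=|r|^2+u_3^2,\qquad r-\frac{r'}h=\frac{q'}h+\rho b_+.$$
As $r$ is bounded, the second identity gives $r=T_h(q'/h+\rho b_+)$. Proposition \ref{prop:jost} yields $\|\rho\|_{L^2}^2\le\|\rho\|_{L^\infty}\|\rho\|_{L^1}\le A/h$. Since $T_h$ is a contraction of $L^2$, we obtain $\|r-T_hu'\|_{L^2}\le Ah^{-1/2}$, and then
$$\big\|2h\rho-|T_hu'|^2-u_3^2\big\|_{L^1}\le Ah^{-1/2}.$$
This implies \eqref{density}. The symbol of $T_h$ is $h/(h-i\xi)$, so that $\|T_hu'\|_{L^2}^2=\|u'\|_{L^2}^2-d_h(u)^2$. With Proposition \ref{prop:jost}$(ii)$, this gives \eqref{tail}.
\end{proof}

Letting $\kappa\to\infty$ in \eqref{tail}, we obtain the trace formula
\begin{equation}
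\label{trace}
\Lambda_u(\HH)=E(u).
\end{equation}

\subsection{Conservation laws and compactness}

Let $m$ be a solution. By \eqref{weak}, $\|m(t)-m(\tau)\|_{H^{-1}}\le A|t-\tau|$. Interpolating with the bound on $\partial_xm$ gives
\begin{equation}
\label{holder}
m(t)-m(\tau)\in H^1(\R),\qquad\|m(t)-m(\tau)\|_{L^\infty}\le A|t-\tau|^{1/4}.
\end{equation}
Set $\widehat W:=\diag(\lambda\mu,\lambda\mu,\mu^2)$ and
$$U:=\tfrac i2(Wm)\cdot\sigma,\qquad V:=-\tfrac i2\big(\widehat Wm+W(m\times\partial_xm)\big)\cdot\sigma.$$
We have $Wv\times Ww=\widehat W(v\times w)$ and $m\times(m\times\partial_xm)=-\partial_xm$. Since $\lambda^2-\mu^2=1$, we also have $Wm\times\widehat Wm=-m_3W(m\times e_3)$. Therefore, in the sense of distributions,
\begin{equation}
\label{zc}
\partial_tU-\partial_xV+[U,V]=\tfrac i2\Big(W\big(\partial_tm+\partial_x(m\times\partial_xm)-m_3\,m\times e_3\big)\Big)\cdot\sigma=0.
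\end{equation}

\begin{lem}
\label{lem:F}
There is a continuous map $F:\R\times\R_+\times(\C\setminus\{0\})\to SL_2(\C)$, holomorphic in $z$ and unitary for real $z$, such that $\partial_xF=UF$ for every $t$. For $x$ in a set $X$ of full measure, $F$ is locally absolutely continuous in $t$, with $\partial_tF=VF$.
\end{lem}

\begin{proof}
We denote mollification in $x$ by a subscript $\epsilon$. By \eqref{zc},
$$Z^\epsilon:=\partial_tU_\epsilon-\partial_xV_\epsilon+[U_\epsilon,V_\epsilon]=[U_\epsilon,V_\epsilon]-[U,V]_\epsilon\to0\quad\text{in }L^1_\loc(\R\times[0,\infty)).$$
By Fubini's theorem, along a sequence $\epsilon\to0$ we have $(m\times\partial_xm)_\epsilon(x,\cdot)\to(m\times\partial_xm)(x,\cdot)$ in $L^1_\loc([0,\infty))$ for all $x$ in a set $X$ of full measure. Let $M^\epsilon(x,y,t)$ solve $\partial_xM^\epsilon=U_\epsilon M^\epsilon$ with $M^\epsilon(y,y,t)=I$. It is Lipschitz in $t$, and it converges locally uniformly to the corresponding matrix $M$ for $U$. Variation of constants gives
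$$\partial_tM^\epsilon(x,y)-V_\epsilon(x)M^\epsilon(x,y)+M^\epsilon(x,y)V_\epsilon(y)=\int_y^xM^\epsilon(x,x')Z^\epsilon(x')M^\epsilon(x',y)\,dx'.$$
We integrate in time and let $\epsilon\to0$. This shows that $\partial_tM=V(x)M-MV(y)$ for $x,y\in X$. Fix $y\in X$, and let $B$ solve $\partial_tB=V(y,t)B$ with $B(0)=I$. We take $F(x,t):=M(x,y,t)B(t)$. The remaining properties hold because $U$ and $V$ are traceless, holomorphic in $z$, and anti-Hermitian for real $z$.
\end{proof}

Let $\Phi^0_\pm$ be Jost vectors of $m^0$. With $\Theta(x,t):=\mu(x-\lambda t)$, we set
\begin{equation}
\label{evol}
\Phi_\pm(x,t,z):=e^{\mp i\Theta(x,t)/2}F(x,t,z)F(0,0,z)^{-1}\Phi^0_\pm(0,z).
\end{equation}

\begin{prop}
\label{prop:cons}
The maps \eqref{evol} are Jost vectors of $m(t)$. Hence $a_{m(t)}$, $\Lambda_{m(t)}$ and $E(m(t))$ do not depend on $t$. Moreover,
\begin{equation}
\label{equi}
\lim_{h\to\infty}\ \sup_{t\ge0}d_h(m(t))=0,
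\end{equation}
and the family $\{m(\cdot+y,t):y\in\R,\ t\ge0\}$ is relatively compact in $H^1_\loc(\R)$.
\end{prop}

\begin{proof}
Only the normalization in \eqref{jost} has to be checked. We treat $\Phi_+$, the other case being symmetric. Fix $t$ and $z$. Since $\partial_xm\in L^2(\R\times(0,t))$, there are points $x_k\in X$, with $x_k\to+\infty$, such that $\int_0^t|\partial_xm(x_k,\tau)|\,d\tau\to0$. By \eqref{holder}, $m(x_k,\tau)-m^0(x_k)\to0$ for each $\tau$. As $m_3^0(x_k)\to0$, it follows that
$$V(x_k,\cdot)+\tfrac i2\lambda\mu\,m^0(x_k)\cdot\sigma\to0\quad\text{in }L^1(0,t).$$
Now $\partial_\tau\Phi_+=(V+i\lambda\mu/2)\Phi_+$, and $(I-m^0(x_k)\cdot\sigma)\Phi_+^0(x_k)\to0$ by Proposition \ref{prop:jost}$(i)$. Gronwall's lemma gives $\Phi_+(x_k,t)-\Phi^0_+(x_k)\to0$. Since $|\Phi_+(\cdot,t)|$ is monotone, it tends to $1$ at $+\infty$.

The conservation of $a$ follows from $\det F=1$, and that of the energy from \eqref{trace}. Then \eqref{tail} gives $d_h(m(t))^2\le d_h(m^0)^2+Ah^{-1/2}$, which proves \eqref{equi}.

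Finally, any sequence $m^n$ in the family has a subsequence which converges locally uniformly to some $u\in\boE(\R)$, with $\partial_xm^n\rightharpoonup u'$ in $L^2$. For fixed $h$, $T_h\partial_xm^n\to T_hu'$ pointwise and boundedly, hence in $L^2_\loc$. By \eqref{equi}, $\partial_xm^n\to u'$ in $L^2_\loc$.
\end{proof}

\subsection{Factorization along limit profiles}

In this subsection, $(m^n)$ is any sequence in $\boE(\R)$ with bounded energy.

\begin{lem}
\label{lem:limit}
Assume that $m^n\to u$ locally uniformly. Let $\Phi^n_\pm$ and $\Phi^u_\pm$ be Jost vectors of $m^n$ and $u$. There exist $f_\pm\in\boS$ such that, along a subsequence and locally uniformly,
$$\Phi^n_\pm\to f_\pm\Phi^u_\pm\qquad\text{and}\qquad a_{m^n}\to f_+f_-a_u.$$
\end{lem}

\begin{proof}
By Montel's theorem, a subsequence of $\Phi_\pm^n$ converges to a solution of the differential equation for $u$, which is holomorphic in $z$ and bounded by $1$. By Proposition \ref{prop:jost}$(i)$, it equals $f_\pm\Phi_\pm^u$, where $f_\pm$ is holomorphic and $|f_\pm|\le1$. We then take determinants. Since $|f_\pm|\ge\lim|a_{m^n}|$, Proposition \ref{prop:jost}$(iv)$ shows that $f_\pm\in\boS$.
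\end{proof}

Assume now that, for some $K\ge0$ and all $1\le k,l\le K$,
\begin{equation}
\label{profiles}
m^n(\cdot+y_n^k)\to u^k\ \text{ locally uniformly},\qquad|y_n^k-y_n^l|\to\infty\quad(k\ne l).
\end{equation}
Then $Dm^n(\cdot+y_n^k)\rightharpoonup Du^k$ in $L^2$. Let $I_n$ be intervals such that, for each $k$, the endpoints of $I_n-y_n^k$ tend to $-\infty$ and $+\infty$. Expanding the square, we get
\begin{equation}
\label{pyth}
\frac12\Big\|Dm^n-\sum_{k=1}^KDu^k(\cdot-y_n^k)\Big\|^2_{L^2(I_n)}=E_{I_n}(m^n)-\sum_{k=1}^KE(u^k)+o(1).
\end{equation}
We measure what is left away from the profiles by setting $\Omega_n(R):=\R\setminus\bigcup_k[y_n^k-R,y_n^k+R]$ and
$$\eta_*:=\lim_{R\to\infty}\limsup_{n\to\infty}\sup_{x\in\Omega_n(R)}E_{[x,x+1]}(m^n),\qquad E_*:=\lim_{R\to\infty}\limsup_{n\to\infty}E_{\Omega_n(R)}(m^n).$$
These numbers do not increase when we pass to a subsequence.

\begin{lem}
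\label{lem:split}
Assume \eqref{profiles}, and that $a_{m^n}\to a$ locally uniformly. Then $a=f_*\prod_{k=1}^Ka_{u^k}$ for some $f_*\in\boS$, and
$$-\log|f_*(z)|^2\le C(z)E_*\qquad\text{whenever }\eta(z)>\eta_*.$$
\end{lem}

\begin{proof}
We apply Lemma \ref{lem:limit} to each sequence $m^n(\cdot+y_n^k)$, so that $a=f^k_+f^k_-a_{u^k}$. Fix $z$ with $a(z)\ne0$. None of these factors vanishes at $z$. Hence the functions $\rho_n$ and $g_n$ of $m^n$, translated by $y_n^k$, converge locally uniformly to those of $u^k$. Let $f_*:=a/\prod_ka_{u^k}$. By Proposition \ref{prop:jost}$(ii)$,
$$-\log|f_*(z)|^2=\lim_{R\to\infty}\lim_{n\to\infty}\int_{\Omega_n(R)}\rho_n\ge0.$$
Thus the singularities of $f_*$ are removable, $|a|\le|f_*|\le1$, and $f_*\in\boS$.

For large $n$, the set $\Omega_n(R)$ consists of $K+1$ intervals, with right endpoints $y_n^k-R$ and $+\infty$. We have $g_n(+\infty)=0$, and $\lim_R\lim_ng_n(y_n^k-R)=0$ by Proposition \ref{prop:jost}$(ii)$. If $\eta(z)>\eta_*$, Lemma \ref{lem:small} therefore applies on each interval, for $R$ large and then $n$ large. This gives the estimate when $a(z)\ne0$. It extends to the zeros of $a$ by continuity.
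\end{proof}

\section{Soliton resolution in the spectral framework}

In this section, $m$ is a solution, $\Phi_\pm$ are given by \eqref{evol}, $a:=a_{m^0}$ and $\Lambda:=\Lambda_{m^0}$.

\subsection{Proof of Theorem \ref{thm:res}}

Let $t_n\to+\infty$ and $x_n\in\R$. By Proposition \ref{prop:cons} and Lemma \ref{lem:limit}, we have along a subsequence
\begin{equation}
\label{setting}
\frac{x_n}{t_n}\to c\in[-\infty,+\infty],\quad m(\cdot+x_n,t_n)\to u\ \text{ in }H^1_\loc,\quad\Phi_\pm(\cdot+x_n,t_n,\cdot)\to f_\pm\Phi^u_\pm.
\end{equation}
Then $a=f_+f_-a_u$, so that
\begin{equation}
\label{three}
\Lambda=\Lambda_{f_+}+\Lambda_u+\Lambda_{f_-}.
\end{equation}
The factors $f_+$ and $f_-$ record what has escaped to the right and to the left of $x_n$. The key point is that all the faster spectrum escapes to the right, and all the slower spectrum to the left.

\begin{prop}
\label{prop:key}
Under \eqref{setting}, we have
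$$(\Lambda_u+\Lambda_{f_-})(\{\gc>c\})=0\qquad\text{and}\qquad(\Lambda_u+\Lambda_{f_+})(\{\gc<c\})=0.$$
In particular, $\Lambda_u$ is carried by $\{\gc=c\}$.
\end{prop}

We postpone the proof to the next subsection, and first derive the theorem.

\begin{proof}[Proof of $(i)$]
It suffices to show that every sequence $t_n\to+\infty$ has a subsequence along which \eqref{distrib} holds. Take $x_n=ct_n$ in \eqref{setting}. Since $\Lambda(\{\gc=c\})=0$, Proposition \ref{prop:key} and \eqref{three} show that $\Lambda_u=0$ and that $\Lambda_{f_+}$ is the restriction of $\Lambda$ to $\{\gc>c\}$. Thus $|a_u|\equiv1$, which forces $|\Phi_+^u|\equiv1$. For $z=i\kappa$ with $\kappa$ large, we obtain
$$\int_{ct_n}^{+\infty}h\rho(x,t_n)\,dx=-h\log|\Phi_+(ct_n,t_n,i\kappa)|^2\to-h\log|f_+(i\kappa)|^2.$$
By \eqref{density} and \eqref{equi}, the difference between the left-hand side and $E_{[ct_n,\infty)}(m(t_n))$ tends to $0$ as $\kappa\to\infty$, uniformly in $n$. By \eqref{mass}, the right-hand side tends to $\Lambda_{f_+}(\HH)=\Lambda(\{\gc>c\})$.
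\end{proof}

\begin{proof}[Proof of $(ii)$]
Set $m^n:=m(t_n)$. We select the profiles by induction. Suppose that $K\ge0$ profiles satisfying \eqref{profiles} have been found, and let $\eta_K$ be the corresponding number $\eta_*$. If $\eta_K=0$, we stop and set $J:=K$. Otherwise, along a subsequence, there are points $y_n^{K+1}$ whose distances to the previous ones tend to infinity, and such that the energy of $m^n$ on $[y_n^{K+1},y_n^{K+1}+1]$ is at least $\eta_K/2$. We extract as in \eqref{setting}, and obtain a speed $c^{K+1}$ and a limit $u^{K+1}$. The convergence is strong in $H^1_\loc$, so that $E(u^{K+1})\ge\eta_K/2$. By Proposition \ref{prop:key}, the non-zero measure $\Lambda_{u^{K+1}}$ is carried by $\{\gc=c^{K+1}\}$. In particular, $c^{K+1}$ is finite. If the process does not stop, we set $J:=\infty$ and take a diagonal subsequence.

For each $K$, Lemma \ref{lem:split} gives $a=f_*^K\prod_{k\le K}a_{u^k}$ with $f^K_*\in\boS$. Hence $\sum_k\Lambda_{u^k}\le\Lambda$. By \eqref{trace}, $\sum_kE(u^k)\le E(m^0)$, and so $\eta_K\to0$ as $K\to J$. Given $\zeta\in\C_+$, choose $K$ with $\eta_K<\eta(\zeta)$. Then $f_*^K(\zeta)\ne0$ by Lemma \ref{lem:split}, which proves the equality of the measures on $\C_+$.

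Consider finally the norm in \eqref{uloc}. For $x\notin\Omega_n(R)$, it tends to $0$ uniformly, by the strong local convergence. For $x\in\Omega_n(R)$, the contribution of the profiles tends to $0$ as $R\to\infty$. Thus the upper limit in $n$ is at most $(2\eta_K)^{1/2}$, and \eqref{uloc} follows.
\end{proof}

\begin{proof}[Proof of $(iii)$]
The set $\Delta:=\{c_-<\gc<c_+\}$ does not meet the real axis, and it contains finitely many eigenvalues by \eqref{compact}. By $(ii)$, the restriction of $\Lambda$ to $\Delta$ is $\sum_{k\in\boK}\Lambda_{u^k}$. Hence $\boK$ is finite, and the corresponding maps are multi-solitons. By $(i)$ and \eqref{trace},
$$E_{[c_-t_n,c_+t_n]}(m(t_n))\to\Lambda(\Delta)=\sum_{k\in\boK}E(u^k).$$
Now \eqref{strong} follows from \eqref{pyth}.
\end{proof}

\subsection{Localization of the spectrum of the limit profile}

We now prove Proposition \ref{prop:key}. Fix $x,y\in\R$, and set
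$$\Theta_n:=\mu(x+x_n-y-\lambda t_n),\qquad G_n(z):=e^{-i\Theta_n/2}F(x+x_n,t_n,z)F(y,0,z)^{-1}.$$
By Lemma \ref{lem:F}, $G_n$ is holomorphic on $\C\setminus\{0\}$, and its operator norm satisfies
\begin{equation}
\label{G-real}
\|G_n(z)\|=1\qquad\text{for }z\in\R\setminus\{0\}.
\end{equation}
For $z\in\C_+$, formula \eqref{evol} gives
$$G_n\Phi^0_+(y)=\Phi_+(x+x_n,t_n),\qquad G_n\Phi_-^0(y)=e^{-i\Theta_n}\Phi_-(x+x_n,t_n).$$
By Cramer's rule, for every $\xi\in\C^2$,
\begin{equation}
\label{cramer}
aG_n\xi=\det\big(\xi,\Phi^0_-(y)\big)\Phi_+(x+x_n,t_n)+e^{-i\Theta_n}\det\big(\Phi^0_+(y),\xi\big)\Phi_-(x+x_n,t_n).
\end{equation}
Moreover,
$$|e^{-i\Theta_n}|=\exp\big(h\,(x+x_n-y-\gc(z)t_n)\big).$$
Let $Q$ be a compact subset of $\{z\in\HH:\gc(z)>c\}$. For large $n$, this modulus is at most $1$ on $Q$, and it tends to $0$ at each point of $Q\cap\C_+$. Set $f:=f_-a_u=a/f_+$. From \eqref{cramer} and \eqref{setting}, we obtain, at all points of $Q\cap\C_+$ where $a\ne0$,
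\begin{equation}
\label{G-bound}
\|G_n\|\le\frac2{|a|}\quad\text{for }n\ge n_0(x,y,Q),\qquad\text{and}\qquad\lim_{n\to\infty}\|G_n\|=\frac{|\Phi_-^0(y)|\,|\Phi_+^u(x)|}{|f|}.
\end{equation}
We have to show that $\Lambda_f$ vanishes near each point $z_0\in\HH$ with $\gc(z_0)>c$.

\medskip
\noindent\emph{Case 1: $z_0\in\C_+$.} Let $Q\subset\C_+\cap\{\gc>c\}$ be a closed disc centred at $z_0$, with no zero of $a$ on its boundary. Set $M:=2/\min_{\partial Q}|a|$, which does not depend on $x$, $y$ or $n$. By \eqref{G-bound} and the maximum principle, $\|G_n\|\le M$ on $Q$ for large $n$. We let $n\to\infty$, and then $x\to+\infty$ and $y\to-\infty$. This gives $|f|\ge1/M$ on $Q$, first away from the zeros of $a$, and then everywhere by continuity. Hence $f$ has no zero in $Q$.

\medskip
\noindent\emph{Case 2: $z_0\in\R\setminus\{0\}$.} The function $a$ is bounded and not identically zero. It therefore has countably many zeros, and a non-zero vertical limit at almost every real point. So we can choose a rectangle
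$$Q=[\beta_1,\beta_2]+i[0,\beta_3]\subset\{\gc>c\},\qquad\beta_1<z_0<\beta_2,$$
such that $|a|\ge2/M$ on its top side and on its two vertical sides, for some $M\ge2$. Again, $M$ does not depend on $x$, $y$ or $n$. Let $\omega$ be the harmonic measure of these three sides in $Q$. The function $\log\|G_n\|$ is subharmonic and continuous on $Q$. It vanishes on the base by \eqref{G-real}, and for large $n$ it is at most $\log M$ on the other sides by \eqref{G-bound}. Hence
$$\log\|G_n\|\le\omega\log M\qquad\text{in the interior of }Q.$$
Taking the same limits as in Case 1, we get
$$0\le-\log|f|\le\omega\log M\qquad\text{in the interior of }Q.$$
Now $\omega(\beta+i\tau)\to0$ as $\tau\to0$, locally uniformly for $\beta\in(\beta_1,\beta_2)$. By \eqref{riesz}, the same is true of the Poisson integral of $\Lambda_f^\R$. A measure is the vague limit of its Poisson integrals on horizontal lines, so that $\Lambda_f^\R((\beta_1,\beta_2))=0$.

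\medskip
This proves the first identity. For the second one, we use $\tilde G_n:=e^{i\Theta_n}G_n$, which also satisfies \eqref{G-real}. On compact subsets of $\{\gc<c\}$, formula \eqref{cramer} gives
$$\|\tilde G_n\|\le\frac2{|a|}\quad\text{for large }n,\qquad\text{and}\qquad\lim_{n\to\infty}\|\tilde G_n\|=\frac{|\Phi_+^0(y)|\,|\Phi_-^u(x)|}{|f_+a_u|}.$$
We repeat the two cases, this time with $x\to-\infty$ and $y\to+\infty$. \qed

\section{Asymptotic stability in the original framework}

\subsection{Proof of Theorem \ref{thm:stab}}

We first define the sign of an eigenvalue. Let $u\in\boE(\R)$. When $a_u(z)\ne0$, let $P(x,z)$ be the projection onto $\Phi_+$ along $\Phi_-$:
$$P\xi=\frac{\det(\xi,\Phi_-)}{a_u}\Phi_+,\qquad P=:\tfrac12(I+Y\cdot\sigma).$$
From $P^2=P$ and $\partial_xP=[U,P]$, we get
\begin{equation}
\label{Y}
Y\cdot Y=1,\qquad\partial_xY=-Wu\times Y.
\end{equation}
For $|z|=1$, Proposition \ref{prop:jost}$(iii)$ shows that $\Phi_\pm$ is proportional to $\sigma_1\overline{\Phi_\pm}$. Hence no component of $\Phi_\pm$ vanishes there, and $P=\sigma_1\overline P\sigma_1$. This means that
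\begin{equation}
\label{Y-circle}
Y_1,Y_2\in\R\quad\text{and}\quad Y_3\in i\R\qquad\text{when }|z|=1.
\end{equation}
For a simple eigenvalue $\zeta$ with $|\zeta|=1$, consider
\begin{equation}
\label{sign}
\Res_{z=\zeta}\frac{Y_3(x,z)}z,\qquad\text{where}\qquad Y_3=\frac{\Phi_{+,1}\Phi_{-,2}+\Phi_{+,2}\Phi_{-,1}}{a_u}.
\end{equation}
This residue equals $\lim_{\tau\to0}i\tau Y_3(x,\zeta e^{i\tau})$, which is real by \eqref{Y-circle}. It also equals $2\Phi_{+,1}\Phi_{-,2}/(\zeta a_u'(\zeta))$, which is non-zero and continuous in $x$. Its sign is thus independent of $x$, and we call it the \emph{sign} of $\zeta$. It is invariant under translations and rotations $R_\theta$. It is conserved by every solution, because the maps \eqref{evol} are continuous in $t$.

\begin{lem}
\label{lem:sign}
Let $m^n\to u$ locally uniformly, with bounded energy, and let $a_{m^n}\to a$ locally uniformly. Let $\zeta$, with $|\zeta|=1$, be an eigenvalue of $u$ and a simple zero of $a$. For large $n$, the map $m^n$ has exactly one eigenvalue near $\zeta$. It is simple, lies on the unit circle, tends to $\zeta$, and has the same sign as $\zeta$.
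\end{lem}

\begin{proof}
Hurwitz's theorem gives a unique simple zero $\zeta_n\to\zeta$. By uniqueness and symmetry, $\zeta_n=1/\bar\zeta_n$. By Lemma \ref{lem:limit}, $\zeta$ is a simple eigenvalue of $u$. The factors $f_\pm$ cancel in $Y$, so the functions $Y_3(0,\cdot)$ of $m^n$ converge to that of $u$, uniformly on a small circle around $\zeta$. Hence the residues \eqref{sign} converge.
\end{proof}

The proof of the theorem relies on two more statements, which we prove in the next subsections. The first one takes the place of the Liouville type theorem of \cite{Bahri1}.

\begin{prop}
\label{prop:liouville}
Multi-solitons are real-analytic, and those with given eigenvalues are determined by finitely many real parameters. The multi-solitons of order one are exactly the maps $R_\theta u_{c,s}(\cdot-y)$. The eigenvalue of such a map is $c+i(1-c^2)^{1/2}$, with sign $s$.
\end{prop}

\begin{prop}
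\label{prop:modul}
Let $m$ be a solution. Assume that $c+i(1-c^2)^{1/2}$ is a simple eigenvalue of $m^0$ with sign $s$, and that no other eigenvalue has speed $c$. Then there exist $x,\theta\in\boC^\infty(\R_+,\R)$ such that, as $t\to+\infty$,
$$x'(t)\to c,\qquad\theta'(t)\to0,\qquad R_{-\theta(t)}m(\cdot+x(t),t)\to u_{c,s}\quad\text{in }H^1_\loc(\R).$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
We claim that, for $\alpha$ small and $L$ large, \eqref{close} has the following consequence. The eigenvalues of $m^0$ with $|\gc|\le\gamma$ are $N$ distinct simple eigenvalues $\tilde c_j+i\tilde\nu_j$ on the unit circle, with signs $s_j$, and
\begin{equation}
\label{claim}
|\tilde c_j|<\gamma,\qquad|\tilde c_j-c_j|\le\delta,\qquad E(m^0)-\sum_{j=1}^N2\tilde\nu_j\le\frac{\delta^2}2.
\end{equation}
Otherwise, there are maps $m^n$ which violate the claim and satisfy \eqref{close} with $\alpha=1/n$, $L=n$, points $y_n^k$ and angles $\phi_n^k$. We may assume that the angles converge and, after rotating each $u^k$, that they tend to $0$. We may also assume that $a_{m^n}\to a$. Then \eqref{profiles} holds with $K=J$ and $\eta_*=E_*=0$. Moreover, by \eqref{trace},
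$$E(m^n)\to\sum_{k=1}^JE(u^k)=\sum_{j=1}^N2(1-c_j^2)^{1/2}.$$
By Lemma \ref{lem:split}, $|a|=\prod_k|a_{u^k}|$. So the zeros of $a$ are the $N$ points $c_j+i(1-c_j^2)^{1/2}$, and they are simple. Lemma \ref{lem:sign}, applied to the sequences $m^n(\cdot+y_n^k)$, provides $N$ eigenvalues of $m^n$ with the required properties. By \eqref{compact} and Hurwitz's theorem, there is no other eigenvalue with $|\gc|\le\gamma$ when $n$ is large. This contradiction proves the claim.

Proposition \ref{prop:modul} now applies to each speed $\tilde c_j$, and gives \eqref{conv-loc}. In particular, $x_j(t)/t\to\tilde c_j$, so the solitons move away from each other and from $\pm\gamma t$. By Theorem \ref{thm:res}$(i)$, the energy of $m(t)$ on $[-\gamma t,\gamma t]$ tends to $\sum_j2\tilde\nu_j=\sum_jE(u_{\tilde c_j,s_j})$. We use \eqref{pyth} along any sequence of times for which the rotations $R_{\theta_j(t)}$ converge. On $[-\gamma t,\gamma t]$, it gives the first limit in \eqref{conv-cone}. On $\R$, it gives $\|\eps(t)\|^2_{L^2}\to2E(m^0)-\sum_j4\tilde\nu_j$, and the second one follows from \eqref{claim}.
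\end{proof}

\subsection{Proof of the Liouville type theorem}

We prove Proposition \ref{prop:liouville}. Let $u$ be a multi-soliton with eigenvalues $\zeta_1,\ldots,\zeta_N$, and fix $x$. The bounded functions $\Phi_\pm(x,\cdot)$ have boundary values almost everywhere on $\R$. These have norm at most one and a determinant of modulus one, so they are orthonormal. Hence the boundary values of $P$ are Hermitian. The matrix
$$H(x,z):=P(x,z)\prod_{j=1}^N(z-\zeta_j)(z-\bar\zeta_j)$$
is holomorphic on $\C_+$, with $\|H\|\le\prod_j|z-\bar\zeta_j|^2$ and Hermitian boundary values. By Morera's theorem and dominated convergence, the formula $H(x,\bar z)=H(x,z)^*$ extends it to an entire function. It is therefore a polynomial of degree at most $2N$ with Hermitian coefficients. By Proposition \ref{prop:jost}$(iv)$, $b_\pm(x,i\kappa)\to\pm u(x)$ as $\kappa\to\infty$. So the leading coefficient is $\frac12(I+u(x)\cdot\sigma)$. The equation $\partial_xH=[U,H]$ then yields an autonomous polynomial differential system for the coefficients of $H$. Hence $u$ is real-analytic, and it is determined by $H(0,\cdot)$.

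Let $N=1$. By symmetry, the eigenvalue is $\zeta=c+i\nu$ with $c^2+\nu^2=1$, and $(z-\zeta)(z-\bar\zeta)=2z(\lambda-c)$. Thus $(\lambda-c)Y$ is a combination of $z$, $1$ and $z^{-1}$ with coefficients in $\R^3$, and the coefficient of $z$ is $u/2$. Set $\check u:=u-u_3e_3$. In view of \eqref{Y-circle},
\begin{equation}
\label{Y-one}
(\lambda-c)Y=\lambda\check u+A+\mu u_3e_3,
\end{equation}
for a real horizontal vector $A(x)$. We insert this into \eqref{Y} and use $\mu^2=\lambda^2-1$. The first equation gives
$$u\cdot A=-c,\qquad|A|^2=c^2+u_3^2.$$
The second one reads
$$\lambda\check u'+A'+\mu u_3'e_3=-\lambda u_3\,e_3\times A-u_3\,e_3\times\check u-\mu\,\check u\times A.$$
The functions $1$, $\lambda$ and $\mu$ are linearly independent, so that $u'=A\times u$. Consequently,
$$|u'|^2=u_3^2,\qquad u\times u'=A+cu,\qquad(u\times u')_3=cu_3.$$
Since $(u_3')^2+(u\times u')_3^2=(1-u_3^2)|u'|^2$, we find $(u_3')^2=u_3^2(\nu^2-u_3^2)$. The function $u_3$ is analytic and square integrable, and it is not zero because $E(u)=2\nu>0$. Hence $u_3=s\nu\sech(\nu(\cdot-y))$ for some $s\in\{\pm1\}$ and $y\in\R$. On $(y,+\infty)$, the function $u_1+iu_2$ does not vanish, and its argument has derivative $cu_3/(1-u_3^2)$. The same holds for $u_{c,s}(\cdot-y)$. So $u=R_\theta u_{c,s}(\cdot-y)$ on this half-line for some $\theta$, and then on $\R$ by analyticity. By \eqref{Y-one} and $z\lambda'(z)=\mu$, the residue \eqref{sign} equals $u_3(x)$. Its sign is $s$.

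Conversely, let $u=u_{c,s}$ and $z=c+i\nu$, so that $\lambda=c$ and $\mu=i\nu$. Substitution shows that $\psi(x):=\sech(\nu x)^{1/2}\,(1,is)^T$ solves $\psi'=U\psi$. Both maps $e^{\mp i\mu x/2}\psi$ are bounded, hence proportional to $\Phi_\pm$. Therefore $a_u(z)=0$ and $\Lambda_u\ge2\nu\delta_z$. Since $E(u)=2\nu$, the trace formula \eqref{trace} gives $\Lambda_u=2\nu\delta_z$. \qed

\subsection{Proof of Proposition \ref{prop:modul}}

Let $\zeta:=c+i\nu$ be the eigenvalue under consideration, and let $t_n\to+\infty$. We use three facts.

\begin{itemize}
\item[(a)] If $x_n/t_n\to c$, then any locally uniform limit $u$ of $m(\cdot+x_n,t_n)$ is either a horizontal constant or a soliton with speed $c$ and sign $s$. Indeed, $\Lambda_u\le2\nu\delta_\zeta$ by \eqref{three} and Proposition \ref{prop:key}. We then use \eqref{trace}, Proposition \ref{prop:liouville} and Lemma \ref{lem:sign}. In both cases, $u$ solves \eqref{TWE}.
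\item[(b)] Along a subsequence of $(t_n)$, a soliton does occur for some such points $x_n$. This follows from Theorem \ref{thm:res}$(ii)$.
\item[(c)] Solitons with speed $c$ cannot occur at two sequences of points whose distance tends to infinity. This follows from Lemma \ref{lem:split}, because $\zeta$ is simple.
\end{itemize}

Let $d$ be a metric for locally uniform convergence. By (a) and (b),
$$\inf_{y,\phi\in\R}\Big(\Big|\frac yt-c\Big|+d\big(R_{-\phi}m(\cdot+y,t),u_{c,s}\big)\Big)\to0\qquad\text{as }t\to+\infty.$$
So there are points $y_n$, with $y_n/n\to c$, and angles $\phi_n$, such that the maps
$$m^n(x,\tau):=R_{-\phi_n}m(x+y_n,n+\tau),\qquad n\in\N,$$
satisfy $m^n(\cdot,0)\to u_{c,s}$. By \eqref{holder} and the energy bound, they are equicontinuous on $\R\times[0,1]$. Any limit point $m^\infty$ solves \eqref{weak}, since $m^n$ converges locally uniformly and $\partial_xm^n$ weakly. By (a), each map $m^\infty(\cdot,\tau)$ solves \eqref{TWE}. Equation \eqref{weak} then reduces to $\partial_\tau m^\infty+c\,\partial_xm^\infty=0$. Therefore the whole sequence converges:
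\begin{equation}
\label{flow}
m^n(x,\tau)\to u_{c,s}(x-c\tau)\qquad\text{locally uniformly on }\R\times[0,1].
\end{equation}

At time $n+1$, we thus see a soliton both at $y_n+c$ and at $y_{n+1}$. By (c), the sequence $y_{n+1}-y_n-c$ is bounded. Any limit point $(y,\phi)\in\R\times(\R/2\pi\mathbb Z)$ of $(y_{n+1}-y_n-c,\phi_{n+1}-\phi_n)$ satisfies $R_{-\phi}u_{c,s}(\cdot+y)=u_{c,s}$. The third component gives $y=0$, and then $\phi=0$. After adding multiples of $2\pi$ to the angles, we obtain
$$y_{n+1}-y_n\to c,\qquad\phi_{n+1}-\phi_n\to0.$$
Let $\chi$ be a smooth function on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. For $\tau\in[0,1]$, set
$$x(n+\tau):=y_n+c\tau+\chi(\tau)(y_{n+1}-y_n-c),\qquad\theta(n+\tau):=\phi_n+\chi(\tau)(\phi_{n+1}-\phi_n).$$
These functions are smooth, with $x'\to c$ and $\theta'\to0$. By \eqref{flow}, $R_{-\theta(t)}m(\cdot+x(t),t)\to u_{c,s}$ locally uniformly. The convergence holds in $H^1_\loc(\R)$ by Proposition \ref{prop:cons}. \qed

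\end{document}
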